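\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\remark{{\medskip\noindent\bf Remark:\hspace{0.5em}}}
\def\Rst{{\mathbb R}}
\def\Zst{{\mathbb Z}}
\def\corr{{\cal M}}
\def\diag{\operatorname{diag}}

\begin{document}

\title{Real Grassmannian Frames and Hadamard Matrices of Order $2^t n$ with $t=O(\log\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many constructions of optimal real Grassmannian frames need a Hadamard
matrix as input. Since Seberry's work of 1976 it has been known that a
Hadamard matrix of order $2^tn$ exists once $t$ exceeds a multiple of
$\log n$, and later work has reduced the constant. We show that
$t\ge C\log\log n$ suffices for every $n\ge 4$. In particular the gaps
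between Hadamard orders up to $x$ are bounded by a power of $\log x$.
We first introduce a matrix-valued version of Golay pairs whose lengths can
be both added and multiplied. We then combine these two operations with
results on smooth numbers and on short character sums. Finally we derive
optimal real Grassmannian frames, nearly unbiased pairs of real bases in all
large dimensions with the best possible error exponent, and binary
signature sets for CDMA.
\end{abstract}

\noindent
{\em Key words:} Grassmannian frame, equiangular tight frame, Hadamard matrix,
Golay pair, signed group, smooth numbers, complete complementary code.

\section{Introduction}

A redundant system of vectors cannot be orthogonal, but one can ask that its
elements be as weakly correlated as possible. Strohmer and Heath~\cite{SH03}
called a system of $N$ unit vectors $\{f_k\}_{k=1}^N$ in dimension $m$ a
{\em Grassmannian frame} if it minimizes
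$\corr=\max_{k\neq l}|\langle f_k,f_l\rangle|$. The Welch
bound~\cite{Wel74,SH03} states that
\begin{equation}\label{welch}
\corr\ge\sqrt{\frac{N-m}{m(N-1)}},
\end{equation}
with equality exactly for equiangular tight frames. Following~\cite{SH03} we
call these frames {\em optimal}. One of the two problems posed there is how
to construct Grassmannian frames.

Over the complex numbers one has continuous parameters to work with, and new
optimal frames continue to be found~\cite{IJM24,Gla26}. Over the reals the
Gram matrix of an optimal frame is determined by a pattern of signs, and
the problem leads quickly to Hadamard matrices. An optimal frame of $m+1$
vectors with entries $\pm1/\sqrt m$ exists if and only if there is a Hadamard
matrix of order $m+1$. Two mutually unbiased bases of $\Rst^m$ exist if and
only if there is one of order $m$. The real Steiner frames of~\cite{GS70,FMT12}
are built from Hadamard matrices as well.

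The Hadamard conjecture predicts a Hadamard matrix of order $4n$ for every $n$.
The results known to us that apply to all $n$ give the order $2^tn$ for
$t\ge b\log n+O(1)$, with a constant $b>0$. The factor $2^t$ is then a power
of $n$. In this paper we replace $b\log n$ by $C\log\log n$, so that $2^t$
becomes a power of $\log n$.

The proof rests on a class of polynomial matrices that generalize Golay pairs.
Each has a length and a block size, and gives a Hadamard matrix whose order is
twice their product. Lengths can be added, at the price of multiplying the
block sizes. Lengths can also be multiplied, and this does not increase the
block size at all. It therefore suffices to write $n$ as a short sum of
long products of small numbers, which is a question in analytic number theory.

We do not prove the Hadamard conjecture. The constant $C$ is not computed, and
we do not claim any new small order.

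Section~\ref{s:golay} contains the main theorem, a review of earlier work, and
the algebraic part of the proof. Section~\ref{s:length} contains the
arithmetic part. In Section~\ref{s:appl} we return to frames and their
applications.

\subsection{Notation}

We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural
logarithm. A {\em Hadamard matrix} of order $h$ is an $h\times h$ matrix $H$
with entries $\pm1$ and $HH^T=hI$. If one exists we call $h$ a
{\em Hadamard order}. We set
\[
H_2=\begin{bmatrix}1&1\\1&-1\end{bmatrix},
\]
and for a power of two $D$ we let $H_D$ be the Kronecker power of $H_2$ of
order $D$. A {\em signed permutation matrix} has exactly one nonzero entry,
equal to $\pm1$, in each row and each column.

For a Laurent polynomial $M(z)=\sum_j M_jz^j$ with real square matrices as
coefficients we put $M^*(z)=M(z^{-1})^T$. If $MM^*=cI$ with a constant
$c\ne0$, then $M^*/c$ is the inverse of $M$ over $\Rst(z)$, and so
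$M^*M=cI$ as well. A positive integer is {\em $y$-smooth} if none of its prime
factors exceeds $y$.

\section{Hadamard matrices, complementary sequences, and Golay matrices}
\label{s:golay}

If $h$ is a Hadamard order then so is $2h$. There are thus two natural ways to
measure how far we are from the Hadamard conjecture.

\medskip\noindent
{\bf Problem 1:} Given $n$, how large must $t$ be to make $2^tn$ a Hadamard
order?\\
{\bf Problem 2:} How long can an interval without Hadamard orders be?

\medskip
Our main result addresses both.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that the following holds for every
real $x\ge4$.

\noindent
(a) For all positive integers $n\le x$ and all integers $t\ge C\log\log x$
there is a Hadamard matrix of order $2^tn$.

\noindent
(b) The interval $[x,\,x+(\log x)^{C+1}]$ contains a Hadamard order.
\end{theorem}

The proof is completed in Section~\ref{s:length}. We first describe the
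earlier work, from which several of our ingredients are taken.

\medskip\noindent
{\bf Finite fields:}

Paley~\cite{Pal33} constructed Hadamard matrices of order $q+1$ or $2(q+1)$
for every odd prime power $q$. His conference matrices give the real optimal
frames of redundancy two in~\cite{SH03}. Using Paley's matrices,
de~Launey~\cite{dL09} showed for each $\varepsilon>0$ that
$t=\varepsilon\log n+O(1)$ suffices for a set of odd $n$ of positive density.

\medskip\noindent
{\bf Orthogonal designs and signed groups:}

Seberry~\cite{Wal76} gave the first answer to Problem~1 for all $n$, namely
$t=b\log n+O(1)$ with $b=2$. The constant was lowered to $2/3$ by
Craigen~\cite{Cra95}, to $3/8$ by Craigen, Holzmann and
Kharaghani~\cite{CHK97}, to $1/5$ by Livinskyi~\cite{Liv12}, and to $3/20$ by
Du and Jiang~\cite{DJ24}. The last value gives the bound $O(x^{3/23})$ in
Problem~2.

Craigen's method writes $n$ in terms of $k$ lengths of Golay pairs. It places
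the sequences on disjoint symmetric supports and combines them by means of
signed permutation matrices, which costs $t=O(k)$. Only $(\log x)^{O(1)}$
lengths of real or quaternary Golay pairs are known below $x$. Counting sums
shows that with these lengths some $n$ need $k$ of order at least
$\log n/\log\log n$.

\medskip\noindent
{\bf Complementary sequences:}

Golay~\cite{Gol61} showed that pairs of lengths $a$ and $b$ yield a pair of
length $2ab$. Constructions of this kind can be written as products of
paraunitary matrices, see for instance~\cite{BSp14}.

\medskip
Our addition rule is a form of Craigen's construction, and our multiplication
rule is Golay's with matrix coefficients. The point is to have one class of
objects that is closed under both, so that the output of an addition can
serve as a factor in arbitrarily long products.

\subsection{Construction of Golay matrices}

\begin{definition}\label{def:golay}
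Let $S\subset\Zst$ be finite and nonempty. A $2D\times2D$ Laurent polynomial
$M(z)=\sum_{j\in S}M_jz^j$ is a {\em Golay matrix} with {\em support} $S$ and
{\em block size} $D$ if

\noindent
(i) each $M_j$, $j\in S$, is a $2\times2$ array of $D\times D$ signed
permutation matrices, and

\noindent
(ii) $MM^*=2|S|\,I$.

\noindent
If $S=\{0,\dots,n-1\}$ we say that $M$ has {\em length} $n$. We let $\tau(n)$
be the least integer $d\ge0$ for which there is a Golay matrix of length $n$
and block size $2^d$.
\end{definition}

For $D=1$ each row of a Golay matrix of length $n$ is an ordinary Golay pair.
The constant matrix $H_2$ shows that $\tau(1)=0$. Replacing $M$ by
$M\otimes I_2$ doubles the block size, so every block size $2^d$ with
$d\ge\tau(n)$ occurs.

It is useful to restate (i). Give the first $D$ indices the {\em class} $0$
and the last $D$ indices the class $1$. Then (i) says that the nonzero entries
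of $M_j$ are $\pm1$, that each row has exactly one nonzero entry in the
columns of each class, and that each column has exactly one in the rows of
each class. Any other division of the indices into two classes of equal size
will do, since we may reorder them.

\begin{lemma}\label{le:had}
There is a Hadamard matrix of order $2^tn$ for every $t\ge\tau(n)+1$.
\end{lemma}

\begin{proof}
Let $M$ be a Golay matrix of length $n$ and block size $D=2^{t-1}$, and put
\begin{equation}\label{defU}
U(z)=(I_2\otimes H_D)M(z)=\sum_{j=0}^{n-1}U_jz^j.
\end{equation}
Each block of $U_j$ is $H_D$ times a signed permutation matrix, so all entries
of $U_j$ are $\pm1$. Moreover $UU^*=2Dn\,I$. Let $Z$ be the $n\times n$ cyclic
shift matrix and $H=\sum_jU_j\otimes Z^j$. The matrices
$Z^0,\dots,Z^{n-1}$ have disjoint supports which cover all positions, so $H$
has entries $\pm1$. Finally
$HH^T=\sum_{j,l}U_jU_l^T\otimes Z^{j-l}=2Dn\,I$.
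\end{proof}

\begin{theorem}\label{th:rules}
For all positive integers $a$ and $b$,
\begin{align}
\tau(2ab)&\le\max\{\tau(a),\tau(b)\},\label{prod}\\
\tau(a+2b)&\le\tau(a)+\tau(b)+2.\label{sum}
\end{align}
\end{theorem}

\begin{proof}
Let $M$ and $M'$ be Golay matrices of lengths $a$ and $b$, with block sizes
$D$ and $D'$.

For~\eqref{prod} we may assume $D=D'$. Put
\[
P(z)=M(z)\,\diag(I_D,\,z^aI_D)\,M'(z^{2a}).
\]
Then $PP^*=(2a)(2b)I=2(2ab)I$. For $\alpha,\gamma\in\{0,1\}$ the block
$(\alpha,\gamma)$ of $P$ is
\[
\sum_{j=0}^{a-1}\sum_{\beta=0}^{1}\sum_{l=0}^{b-1}
(M_j)_{\alpha\beta}\,(M'_l)_{\beta\gamma}\;z^{\,j+a\beta+2al}.
\]
The exponents run through $0,\dots,2ab-1$ exactly once, and each coefficient
is a product of two signed permutation matrices. Hence $P$ is a Golay matrix
of length $2ab$ and block size $D$.

For~\eqref{sum} let $n=a+2b$ and put
\begin{align*}
A(z)&=z^{-(a-1)}M(z^2),\\
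B(z)&=M'(z^2)\,\diag\big(z^{a+1}I_{D'},\,z^{-(n-1)}I_{D'}\big)\,
(H_2\otimes I_{D'}).
\end{align*}
Clearly $A$ is a Golay matrix with support
\[
S_A=\{-(a-1),-(a-3),\dots,a-1\}.
\]
The block $(\alpha,\gamma)$ of $B$ is
$z^{a+1}M'_{\alpha0}(z^2)+(-1)^\gamma z^{-(n-1)}M'_{\alpha1}(z^2)$. The two
terms involve disjoint sets of exponents, and $BB^*=4b\,I$. So $B$ is a Golay
matrix with support
\[
S_B=\{\pm(a+1),\pm(a+3),\dots,\pm(n-1)\}.
\]
The sets $S_A$ and $S_B$ are disjoint and symmetric about $0$. Now define
\[
Q=\begin{bmatrix}
A\otimes I_{2D'}&I_{2D}\otimes B\\
-I_{2D}\otimes B^*&A^*\otimes I_{2D'}
\end{bmatrix}.
\]
The off-diagonal blocks of $QQ^*$ cancel. Since $AA^*=A^*A=2aI$ and
$BB^*=B^*B=4bI$, we get $QQ^*=2nI$.

It remains to check condition (i). Index the rows and columns of $Q$ by
triples $(\epsilon,p,q)$, where $\epsilon\in\{0,1\}$, $p$ is an index of $A$,
and $q$ is an index of $B$. Let the class of $(\epsilon,p,q)$ be the sum
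modulo $2$ of the classes of $p$ and $q$. Each class then has $4DD'$ elements.
The coefficient of $z^j$ in $Q$ is
\[
\begin{bmatrix}A_j\otimes I&0\\0&A_{-j}^T\otimes I\end{bmatrix}
\ \text{ if } j\in S_A,\qquad
\begin{bmatrix}0&I\otimes B_j\\-I\otimes B_{-j}^T&0\end{bmatrix}
\ \text{ if } j\in S_B.
\]
By the symmetry of the supports, $A_j,A_{-j}^T$ in the first case and
$B_j,B_{-j}^T$ in the second case all have the form required in (i). In the
first case the nonzero entries of row $(\epsilon,p,q)$ lie in two columns
$(\epsilon,p',q)$, with one $p'$ of each class. In the second case they lie in
two columns $(1-\epsilon,p,q')$, with one $q'$ of each class. Either way the
row has exactly one nonzero entry in the columns of each class. The argument
for columns is the same.

Thus $Q$ is a Golay matrix with block size $4DD'$ and support
$\{-(n-1),-(n-3),\dots,n-1\}$. The matrix $z^{n-1}Q(z)$ is a polynomial in
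$z^2$, and replacing $z^2$ by $z$ gives a Golay matrix of length $n$.
\end{proof}

In particular $\tau(2)=0$. Every $n\ge3$ has the form $a+2b$ with
$a\in\{1,2\}$ and $b\ge1$, so $\tau(n)$ is finite for all $n$ by induction.

\begin{corollary}\label{co:prod}
(a) If $b=b_1\cdots b_u$ and $l\ge u-1$, then
$\tau(2^lb)\le\max_i\tau(b_i)$.

\noindent
(b) Let $X,Y\ge1$. If $b\le2^X$ is $2^Y$-smooth and $l\ge2X/Y$, then
$\tau(2^lb)\le\max_{c\le2^Y}\tau(c)$.
\end{corollary}

\begin{proof}
For (a) append factors $1$ until there are $l+1$ factors, and
apply~\eqref{prod} $l$ times. For (b) write $b$ as a product of $u\ge1$
integers not exceeding $2^Y$, with $u$ minimal. The product of any two of them
exceeds $2^Y$. Hence $\lfloor u/2\rfloor\le X/Y$, so $u-1\le2X/Y$ and (a)
applies.
\end{proof}

\noindent
{\bf Example:} By Corollary~\ref{co:prod} and~\eqref{sum} we have
$\tau(1+(2a)^u)\le\tau(a)+2$ for every $u\ge1$. Since $3=1+2\cdot1$ and
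$7=1+2\cdot3$, we have $\tau(7)\le4$. So $2^7(14^u+1)$ is a Hadamard order for
all $u\ge1$.

\section{Golay matrices of arbitrary length}\label{s:length}

Each use of~\eqref{prod} introduces a factor $2$, so a long product cannot
affect the lowest binary digits of $n$. We therefore split the digits of $n$
into three ranges. The lowest digits are treated by induction. The middle
digits are matched by a single product, chosen in a suitable residue class.
The remaining digits are matched by a bounded number of very smooth integers.

We need two results from analytic number theory. The first follows from the
theorem of Drappeau and Shao~\cite{DS16} on Waring's problem with smooth
numbers, which builds on work of Harper~\cite{Har16}. Their case of squares
is enough, because the square of a $y$-smooth number is $y$-smooth.

\begin{theorem}[\cite{DS16}]\label{th:DS}
There are absolute constants $s,\kappa,N_0\ge1$ such that every integer
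$N\ge N_0$ is a sum of at most $s$ positive integers, each of which is
$(\log N)^\kappa$-smooth.
\end{theorem}

The second is the case of the modulus $2^j$ in the character sum estimate of
Banks and Shparlinski~\cite{BS19}. It sharpens bounds of Postnikov, Gallagher
and Iwaniec~\cite{Iwa74}.

\begin{theorem}[\cite{BS19}]\label{th:BS}
There are absolute constants $K,\xi,N_1>0$ with the following property. If
$\chi$ is a primitive Dirichlet character modulo $2^j$ and $N$ is an integer
with $N_1\le N\le2^j$, then
\[
\Big|\sum_{N<a\le2N}\chi(a)\Big|\le KN^{1-\xi/\rho^2},
\qquad\text{where }\rho=\frac{j}{\log N}.
\]
\end{theorem}

A standard moment argument turns this into a statement about products.

\begin{lemma}\label{le:res}
Let $k$ be a sufficiently large integer and $l=k^{10}$. Every odd residue
class modulo $2^l$ contains a product of $2k+1$ positive integers, each at
most $2^{k^9+1}$.
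\end{lemma}

\begin{proof}
Put $N=2^{k^9}$ and $q=2^l=N^k$. For a character $\chi$ modulo $q$ let
$T(\chi)=\sum_{N<a\le2N}\chi(a)$. For odd $b$, the number of solutions of
$a_1\cdots a_{2k+1}\equiv b\pmod q$ with all $a_i\in(N,2N]$ is
\begin{equation}\label{count}
\frac{2}{q}\sum_\chi\overline{\chi(b)}\,T(\chi)^{2k+1}.
\end{equation}
The principal character contributes $(N/2)^{2k+1}$ to the sum.

Let $\chi$ be nonprincipal, with conductor $2^j$. As a function on the
integers it equals the primitive character that induces it. If $j\le k^9$,
then $(N,2N]$ consists of full periods and $T(\chi)=0$. Otherwise
Theorem~\ref{th:BS} applies with $\rho\le k$. In both cases
\begin{equation}\label{sup}
|T(\chi)|\le KN\,2^{-\xi k^7}.
\end{equation}

Next let $d_k(n)$ be the number of ordered factorizations of $n$ into $k$
factors. A product of $k$ integers from $(N,2N]$ is at most $w=2^kq$, and each
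residue class modulo $q$ contains $2^k$ positive integers up to $w$.
Orthogonality of characters and the Cauchy--Schwarz inequality give
\[
\sum_\chi|T(\chi)|^{2k}\le q\,2^k\sum_{n\le w}d_k(n)^2 .
\]
We use the elementary bounds $d_k(n)^2\le d_{k^2}(n)$ and
$\sum_{n\le w}d_i(n)\le w(1+\ln w)^{i-1}$. Since $\ln w\le k^{10}+k$, we obtain
for large $k$
\begin{equation}\label{moment}
\sum_\chi|T(\chi)|^{2k}\le4^kq^2(1+\ln w)^{k^2}\le N^{2k}\,2^{k^3}.
\end{equation}
By~\eqref{sup} and~\eqref{moment} the nonprincipal characters contribute at
most $KN^{2k+1}2^{k^3-\xi k^7}$ in absolute value to the sum in~\eqref{count}.
For large $k$ this is less than $(N/2)^{2k+1}$, so~\eqref{count} is positive.
\end{proof}

For real $\Lambda\ge0$ define the nondecreasing function
\[
G(\Lambda)=2+\max\big\{\tau(n):1\le n\le2^{2^\Lambda}\big\}.
\]

\begin{lemma}\label{le:rec}
If $n$ is sufficiently large and $\Lambda=\log\log n$, then
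\begin{equation}\label{rec}
\tau(n)+2\le G\Big(\frac{\Lambda}{10}+1\Big)+G\Big(\frac{9\Lambda}{10}\Big)
+s\,G\big(\log(\kappa\Lambda)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $X=\log n=2^\Lambda$, $k=\lfloor(X/4)^{1/10}\rfloor$ and $l=k^{10}$. For
large $n$ we have
\begin{equation}\label{sizes}
X/5\le l\le X/4,\qquad 2k+2\le2X^{1/10},\qquad k^9+1\le X^{9/10}.
\end{equation}

{\em The lowest digits.} Choose $r$ with $1\le r\le2^{2k+2}$ and
$r\equiv n-2^{2k+1}\pmod{2^{2k+2}}$. Then $b=(n-r)/2^{2k+1}$ is an odd
integer. By~\eqref{sizes},
\begin{equation}\label{low}
\tau(r)+2\le G(\Lambda/10+1).
\end{equation}

{\em The middle digits.} By Lemma~\ref{le:res} there is a product $p$ of
$2k+1$ positive integers, each at most $2^{k^9+1}$, with
$p\equiv b\pmod{2^l}$. Corollary~\ref{co:prod}(a) and~\eqref{sizes} give
\begin{equation}\label{mid}
\tau(2^{2k}p)+2\le G(9\Lambda/10).
\end{equation}

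{\em The remaining digits.} For large $k$ we have
$2^{2k+1}p\le2^{(k^9+2)(2k+1)}\le2^{3l}$. Therefore
$r+2^{2k+1}p\le2^{3l+1}<n$. The difference
$n-r-2^{2k+1}p=2^{2k+1}(b-p)$ is thus a positive multiple of $2^{l+1}$, say
$2^{l+1}n'$.

We claim that $n'=n_1+\dots+n_v$ with $v\le s$ and with each $n_i$ a
$2^{\kappa\Lambda}$-smooth positive integer. If $n'\ge N_0$ this follows from
Theorem~\ref{th:DS}, because $(\log n')^\kappa\le X^\kappa=2^{\kappa\Lambda}$.
If $n'<N_0$ we take $v=1$, as $N_0\le2^{\kappa\Lambda}$ for large $n$.
Now $n_i\le2^X$, and $l\ge X/5\ge2X/(\kappa\Lambda)$ for large $n$. Hence
Corollary~\ref{co:prod}(b) gives
\begin{equation}\label{high}
\tau(2^ln_i)+2\le G\big(\log(\kappa\Lambda)\big).
\end{equation}

Altogether
\[
n=r+2\,(2^{2k}p)+2\,(2^ln_1)+\dots+2\,(2^ln_v).
\]
We apply~\eqref{sum} $v+1$ times and insert~\eqref{low}, \eqref{mid}
and~\eqref{high}. This proves~\eqref{rec}.
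\end{proof}

The first two arguments of $G$ in~\eqref{rec} add up to $\Lambda+1$, and the
third is much smaller. This forces linear growth.

\begin{theorem}\label{th:tau}
There is an absolute constant $C_0$ such that $G(\Lambda)\le C_0\Lambda$ for
all $\Lambda\ge4$. In particular $\tau(n)=O(\log\log n)$.
\end{theorem}

\begin{proof}
Let $\varphi(\Lambda)=\Lambda-\sqrt\Lambda$. For $\Lambda\ge4$ this function
is increasing and at least $2$. Write $\Lambda_1=\Lambda/10+1$,
$\Lambda_2=9\Lambda/10$ and $\Lambda_3=\log(\kappa\Lambda)$. Then
\[
\varphi(\Lambda_1)+\varphi(\Lambda_2)+s\varphi(\Lambda_3)
\le\Lambda+1+s\log(\kappa\Lambda)-\big(\sqrt{0.1}+\sqrt{0.9}\big)\sqrt\Lambda,
\]
and $\sqrt{0.1}+\sqrt{0.9}>1$. So we can fix $\Lambda_0\ge4$ such that for all
$\Lambda\ge\Lambda_0$
\begin{equation}\label{phi}
\Lambda_1,\Lambda_2,\Lambda_3\in[4,\Lambda-1],\qquad
\varphi(\Lambda_1)+\varphi(\Lambda_2)+s\varphi(\Lambda_3)\le\varphi(\Lambda),
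\end{equation}
and such that~\eqref{rec} holds whenever $\log\log n\ge\Lambda_0$.

Put $C_0=G(\Lambda_0)$. We show by induction on $j\ge0$ that
$G\le C_0\varphi$ on $[4,\Lambda_0+j]$. For $j=0$ this holds by monotonicity.
Assume it for $j$. Let $4\le\Lambda'\le\Lambda_0+j+1$ and
$n\le2^{2^{\Lambda'}}$. If $n\le2^{2^{\Lambda_0}}$, then
$\tau(n)+2\le C_0\le C_0\varphi(\Lambda')$. Otherwise $\Lambda=\log\log n$ lies
in $[\Lambda_0,\Lambda']$, and the induction hypothesis applies to
$\Lambda_1,\Lambda_2,\Lambda_3$. Then~\eqref{rec} and~\eqref{phi} give
$\tau(n)+2\le C_0\varphi(\Lambda)\le C_0\varphi(\Lambda')$. Taking the maximum
over $n$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $C=4C_0$ and $\Lambda=\log\log x\ge1$. For $n\le x$ we have
$\tau(n)+1\le G(4\Lambda)\le C\Lambda$, so (a) follows from
Lemma~\ref{le:had}. For (b) take $t=\lceil C\Lambda\rceil$ and
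$n=\lceil x/2^t\rceil\le x$. Then $x\le2^tn<x+2^t$ and
$2^t\le2(\log x)^C\le(\log x)^{C+1}$.
\end{proof}

\remark (i) A bound by a power of $\log\log n$ needs much less number theory.
Balog and S\'ark\"ozy~\cite{BS84} showed that every large $N$ is a sum of
three $\exp(3\sqrt{\ln N\ln\ln N})$-smooth numbers. Write $n=r+2^{l+1}n'$ with
$1\le r\le2^{l+1}$ and $l=\lceil\sqrt{\log n}\,\rceil$, and apply their result
to $n'$. Corollary~\ref{co:prod}(b) and~\eqref{sum} then give
$G(\Lambda)\le4G(\Lambda/2+O(\log\Lambda))$, and hence
$\tau(n)\le(\log\log n)^{2+o(1)}$.\\
(ii) The strength of Theorem~\ref{th:main} is that it applies to every $n$ and
every interval. It does not improve the known lower bounds for the number of
Hadamard orders up to $x$.\\
(iii) The matrices we obtain need not be symmetric or skew. The theorem
therefore gives no new conference matrices.

\section{Applications to frames and communication}\label{s:appl}

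Throughout this section $C$ is the constant of Theorem~\ref{th:main} and
$g(x)=(\log x)^{C+1}$. The constructions are known, and the new input is the
supply of Hadamard matrices.

\subsection{Optimal real Grassmannian frames}

\begin{corollary}\label{co:etf}
(a) Let $n\ge4$, $t\ge C\log\log n$ and $h=2^tn$. There are optimal
Grassmannian frames of $h^2$ vectors in $\Rst^m$ for $m=h(h+1)/2$ and for
$m=h(h-1)/2$.

\noindent
(b) Fix an integer $k\ge2$ that is not divisible by $4$. For every
sufficiently large $x$ there is an integer $h\in[x,x+kg(x)]$ such that, with
$v=(k-1)(h-1)+1$, there is an optimal Grassmannian frame of $vh$ vectors in
$\Rst^{v(h-1)/k}$.
\end{corollary}

\begin{proof}
For (a) we follow Goethals and Seidel~\cite{GS70}. Let $u_1,\dots,u_h$ be the
columns of a Hadamard matrix of order $h$. Let $W$ be the $h^2\times h^2$
matrix whose block $(i,j)$ is $u_ju_i^T$. It is symmetric, has entries $\pm1$
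and diagonal entries $1$, and satisfies $W^2=h^2I$. Its trace is $h^2$, so the
eigenvalue $\pm h$ has multiplicity $h(h\pm1)/2$. Hence $(hI\pm W)/(h\pm1)$ is
the Gram matrix of $h^2$ unit vectors in dimension $h(h\pm1)/2$. All their
mutual inner products have modulus $1/(h\pm1)$, which is the
bound~\eqref{welch}.

For (b) let $t=\lceil C\log\log x\rceil$ and let $k'$ be the odd part of $k$.
The interval contains a multiple $h$ of $2^t$ with $h\equiv2\pmod{k'}$. Since
$h$ is even, $h\equiv2\pmod k$. For large $x$ we have $h/2^t\le x$, so $h$ is
a Hadamard order. Moreover $k\mid v$ and $(k-1)\mid(v-1)$. By Wilson's
theorem~\cite{Wil75}, for large $v$ these conditions guarantee a Steiner
system $S(2,k,v)$. Each of its points lies in $h-1$ blocks. By~\cite{FMT12}
such a system and a Hadamard matrix of order $h$ give a real equiangular tight
frame with the stated parameters.
\end{proof}

\subsection{Nearly unbiased real bases}

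The nearly optimal frames in~\cite{SH03} are unions of orthonormal bases whose
cross-correlations have modulus $1/\sqrt m$. In $\Rst^m$ even two such bases
can exist only if $m$ is a Hadamard order. For an orthogonal $m\times m$ matrix
$V$ let
\[
\delta(V)=\max_{i,j}\big|\sqrt m\,|V_{ij}|-1\big|.
\]
This measures how far the columns of $V$ are from being unbiased to the
standard basis. We can now determine the least possible $\delta(V)$ in odd
dimensions up to a power of $\log m$. The construction is that of Jaming and
Matolcsi~\cite{JM15}.

\begin{corollary}
For every sufficiently large $m$ there is an orthogonal $m\times m$ matrix $V$
with $\delta(V)\le3g(m)/\sqrt m$. If $m\ge3$ is odd, then every orthogonal
$m\times m$ matrix has $\delta(V)>1/(3\sqrt m)$.
\end{corollary}

\begin{proof}
Take a Hadamard matrix $H$ of order $h=m+e$ with $0\le e\le g(m)$. If $e=0$
take $V=H/\sqrt m$. Otherwise write
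\[
\frac{H}{\sqrt h}=\begin{bmatrix}O_{11}&O_{12}\\O_{21}&O_{22}\end{bmatrix},
\qquad V=O_{22}-O_{21}(I+O_{11})^{-1}O_{12},
\]
where $O_{11}$ is $e\times e$. For large $m$ we have
$\|O_{11}\|\le e/\sqrt h\le1/2$. Given $f\in\Rst^m$, put
$y=-(I+O_{11})^{-1}O_{12}f$. The orthogonal matrix $H/\sqrt h$ maps $(y,f)$ to
$(-y,Vf)$, so $V$ is orthogonal. The rows of $O_{21}$ and the columns of
$O_{12}$ have norm $\sqrt{e/h}$. Hence the entries of $V-O_{22}$ have modulus
at most $2e/h$, and $\delta(V)\le e/h+2e\sqrt m/h\le3e/\sqrt m$.

For the lower bound write $\sqrt m\,V=\Sigma+E$, where $\Sigma$ has entries
$\pm1$ and $|E_{ij}|\le\delta(V)$. Then
\[
\Sigma^T\Sigma-mI=-\sqrt m\,(V^TE+E^TV)+E^TE.
\]
For odd $m$ the off-diagonal entries on the left are odd integers. With
$\eta=\sqrt m\,\delta(V)$, Frobenius norms give
$\sqrt{m(m-1)}\le m(2\eta+\eta^2)$. For $m\ge3$ this forces $\eta>1/3$.
\end{proof}

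\subsection{Signature sequences for CDMA}

Uniform tight frames are used as spreading sequences in CDMA~\cite{SH03}, and
binary sequences are the easiest to implement. For any length $m\ge4$, take a
Hadamard matrix of order $N\in[m,m+g(m)]$ and delete $N-m$ of its rows. The
remaining rows are orthogonal, and two columns have inner product at most
$N-m$ in modulus. After scaling we obtain a uniform tight frame in $\Rst^m$
with entries $\pm1/\sqrt m$ and
\[
\corr\le g(m)/m.
\]

If the users are not synchronized, one also needs control of the aperiodic
correlations. A binary {\em complete complementary code}~\cite{SuH88} of size
$L$ and length $n$ gives each of $L$ users $L$ sequences in $\{\pm1\}^n$. The
aperiodic autocorrelations of one user's sequences must sum to zero at every
nonzero shift. The cross-correlations between the corresponding sequences of
two different users must sum to zero at every shift. In polynomial form this
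is an $L\times L$ matrix $U(z)$ of degree $n-1$ with coefficients $\pm1$ and
$UU^*=Ln\,I$. The matrix~\eqref{defU} has exactly these properties, so
Theorem~\ref{th:tau} gives the following.

\begin{corollary}
For every length $n\ge4$ there is a binary complete complementary code of
size at most $(\log n)^{C+1}$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BS84} A.~Balog and A.~S\'ark\"ozy, On sums of integers having small
prime factors~I, {\em Studia Sci. Math. Hungar.} 19 (1984), 35--47.

\bibitem{BS19} W.~D. Banks and I.~E. Shparlinski, Bounds on short character
sums and $L$-functions to a powerful modulus, {\em J. Anal. Math.} 139 (2019),
239--263.

\bibitem{BSp14} S.~Budi\v{s}in and P.~Spasojevi\'c, Paraunitary
generation/correlation of QAM complementary sequence pairs, {\em Cryptogr.
Commun.} 6 (2014), 59--102.

\bibitem{Cra95} R.~Craigen, Signed groups, sequences, and the asymptotic
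existence of Hadamard matrices, {\em J. Combin. Theory Ser. A} 71 (1995),
241--254.

\bibitem{CHK97} R.~Craigen, W.~H. Holzmann and H.~Kharaghani, On the asymptotic
existence of complex Hadamard matrices, {\em J. Combin. Des.} 5 (1997),
319--327.

\bibitem{dL09} W.~de~Launey, On the asymptotic existence of Hadamard matrices,
{\em J. Combin. Theory Ser. A} 116 (2009), 1002--1008.

\bibitem{DS16} S.~Drappeau and X.~Shao, Weyl sums, mean value estimates, and
Waring's problem with friable numbers, {\em Acta Arith.} 176 (2016), 249--299.

\bibitem{DJ24} C.~Du and Y.~Jiang, Golay complementary sequences of arbitrary
length and asymptotic existence of Hadamard matrices, preprint, 2024.

\bibitem{FMT12} M.~Fickus, D.~G. Mixon and J.~C. Tremain, Steiner equiangular
tight frames, {\em Linear Algebra Appl.} 436 (2012), 1014--1027.

\bibitem{Gla26} A.~Glazyrin, New constructions of optimal arrangements of $2d$
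lines in $\mathbb C^d$, arXiv:2608.16116.

\bibitem{GS70} J.~M. Goethals and J.~J. Seidel, Strongly regular graphs derived
from combinatorial designs, {\em Canad. J. Math.} 22 (1970), 597--614.

\bibitem{Gol61} M.~J.~E. Golay, Complementary series, {\em IRE Trans. Inform.
Theory} 7 (1961), 82--87.

\bibitem{Har16} A.~J. Harper, Minor arcs, mean values, and restriction theory
for exponential sums over smooth numbers, {\em Compos. Math.} 152 (2016),
1121--1158.

\bibitem{IJM24} J.~W. Iverson, J.~Jasper and D.~G. Mixon, More on the optimal
arrangement of $2d$ lines in $\mathbb C^d$, arXiv:2410.17379.

\bibitem{Iwa74} H.~Iwaniec, On zeros of Dirichlet's $L$ series, {\em Invent.
Math.} 23 (1974), 97--104.

\bibitem{JM15} P.~Jaming and M.~Matolcsi, On the existence of flat orthogonal
matrices, {\em Acta Math. Hungar.} 147 (2015), 179--188.

\bibitem{Liv12} I.~Livinskyi, {\em Asymptotic existence of Hadamard matrices},
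M.Sc. thesis, University of Manitoba, 2012.

\bibitem{Pal33} R.~E.~A.~C. Paley, On orthogonal matrices, {\em J. Math. Phys.}
12 (1933), 311--320.

\bibitem{Wal76} J.~Seberry Wallis, On the existence of Hadamard matrices,
{\em J. Combin. Theory Ser. A} 21 (1976), 188--195.

\bibitem{SH03} T.~Strohmer and R.~W. Heath, Jr., Grassmannian frames with
applications to coding and communication, {\em Appl. Comput. Harmon. Anal.} 14
(2003), 257--275.

\bibitem{SuH88} N.~Suehiro and M.~Hatori, $N$-shift cross-orthogonal sequences,
{\em IEEE Trans. Inform. Theory} 34 (1988), 143--146.

\bibitem{Wel74} L.~R. Welch, Lower bounds on the maximum cross correlation of
signals, {\em IEEE Trans. Inform. Theory} 20 (1974), 397--399.

\bibitem{Wil75} R.~M. Wilson, An existence theory for pairwise balanced
designs~III, {\em J. Combin. Theory Ser. A} 18 (1975), 71--79.

\end{thebibliography}

\end{document}
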